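\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[The Gromoll filtration of $bP$-spheres]{On the Gromoll filtration of $bP$-spheres and integral Pontryagin--Weiss classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\tEmb}{\mathrm{tEmb}}
\newcommand{\Ebar}{\overline{\mathrm{Emb}}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\GG}{\mathrm{G}}
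\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KSp}{\mathrm{KSp}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\hofiber}{\mathrm{hofiber}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\begin{abstract}
The Gromoll filtration records the least $d$ for which a given exotic sphere comes from a family of diffeomorphisms of the disc $D^d$. We show that every homotopy $(4k-1)$-sphere of odd order that bounds a parallelizable manifold comes from $D^6$, for all $k\geq 2$. More generally, a collection of elements of the groups $bP_{4k}$ comes from a single disc if and only if the $2$-parts of their orders are bounded. The reason is that for every $d\geq 6$ the image of $\pi_{4k}(\GG/\TOP_d)\to\pi_{4k}(\GG/\TOP)=\Z$ has index a power of two, which we determine up to a bounded factor. At odd primes, $\GG/\TOP_6\to \GG/\TOP$ has a section after looping six times. The proofs combine a profinite form of embedding calculus with the congruence subgroups of $\Sp_{2g}(\Z)$.
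\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Smoothing theory \cite{BL,KS} deloops the group of diffeomorphisms of a disc relative to its boundary:
\begin{equation}\label{eq:morlet}
\Diff_\partial(D^d)\simeq\Omega^{d+1}(\TOP_d/\OO_d),\qquad d\neq 4.
\end{equation}
Salvatore and Turchin \cite{ST} recently showed that this equivalence respects the little discs action, and extended it to disc embedding spaces. The stable space $\TOP/\OO$ is understood through surgery: for $q\geq 5$, its $q$-th homotopy group is the group $\Theta_q$ of homotopy spheres. One of the oldest questions about the unstable spaces $\TOP_d/\OO_d$ is how much of $\Theta_q$ they see.

For $q\geq 7$, let $\Theta_q^{(d)}$ be the image of the graphing map
\[
\pi_{q-d-1}\Diff_\partial(D^d)\longrightarrow\pi_0\Diff_\partial(D^{q-1})=\Theta_q,
\]
and put $\Theta_q^{(d)}=\Theta_q$ for $d\geq q$. These subgroups increase with $d$ and form the \emph{Gromoll filtration} \cite{Gromoll}; the traditional notation is $\Gamma^q_{q-d}$. For $d\geq5$, the equivalence \eqref{eq:morlet} identifies $\Theta_q^{(d)}$ with the image of $\pi_q(\TOP_d/\OO_d)\to\pi_q(\TOP/\OO)$, see \cite{BL,CS}.

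One has $\Theta_q^{(q-2)}=\Theta_q$ by Cerf \cite{Cerf} and $\Theta_q^{(3)}=0$ by Hatcher \cite{Hatcher}. Crowley, Schick and Steimle \cite{CS,CSS} found elements of order two in $\Theta_q^{(6)}$ for $q\equiv 1,2\bmod 8$. For $q=4k-1$, Antonelli, Burghelea and Kahn \cite{ABK} constructed non-zero elements of $\Theta_q^{(d)}$ with $d$ about $q/2$. In the other direction, Weiss \cite{Weiss86} found $2$-primary obstructions for the generator of the cyclic group $bP_{4k}\subset\Theta_{4k-1}$ of boundaries of parallelizable manifolds. Our first theorem shows that, on $bP_{4k}$ and down to dimension six, all obstructions are $2$-primary.

\begin{mainthm}\label{th:a}
Let $k\geq 2$, and let $\Sigma\in bP_{4k}$ have order $2^a$ times an odd number.
\begin{enumerate}[(a)]
\item If $a=0$, then $\Sigma\in\Theta_{4k-1}^{(6)}$. That is, $\Sigma$ comes from $\pi_{4k-8}\Diff_\partial(D^6)$.
\item In general, $\Sigma\in\Theta_{4k-1}^{(2a+8)}$.
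\item For every $d$ there is a number $e(d)$, independent of $k$, such that $\Sigma\in\Theta_{4k-1}^{(d)}$ implies $a\leq e(d)$.
\end{enumerate}
\end{mainthm}

This is a consequence of a result on Euclidean bundles. Write $\GG/\TOP_d$ for the homotopy fiber of $B\TOP_d\to B\GG$. It classifies $\R^d$-bundles with a stable fiber homotopy trivialization. Let $i(d,k)$ be the index of the image of
\[
\pi_{4k}(\GG/\TOP_d)\longrightarrow\pi_{4k}(\GG/\TOP)\cong\Z .
\]
The isomorphism on the right is one eighth of the Hirzebruch class $L_k$. If the Pontryagin classes of $\R^d$-bundles vanished above degree $2d$, as those of vector bundles do, the index would be infinite for large $k$. Weiss \cite{Weiss21} discovered that they do not vanish, and his result was much extended in \cite{GRW,KK,KupRand}. These results on the \emph{Pontryagin--Weiss classes} are rational. They can show that $i(d,k)$ is finite, but finiteness says nothing about the finite group $bP_{4k}$. We compute the index up to a factor of at most eight.

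\begin{mainthm}\label{th:b}
Let $n\geq 3$ be odd and $2k>n$. Then
\[
i(2n,k)=2^{\,2k-n+1-\epsilon}\qquad\text{for some }\epsilon=\epsilon(n,k)\in\{0,1,2,3\}.
\]
In particular, $i(d,k)$ is a power of two for all $d\geq 6$ and $k\geq 2$.
\end{mainthm}

At odd primes the statement holds at the level of spaces.

\begin{mainthm}\label{th:c}
For $d\geq 6$ and every odd prime $p$, the map $\Omega^6_0(\GG/\TOP_d)\to\Omega^6_0(\GG/\TOP)$ has a homotopy section after $p$-completion.
\end{mainthm}

The proofs start from Weiss's idea \cite{Weiss21}, developed by Kupers \cite{Kupers}, that a family of self-embeddings of a punctured $\#^g(S^n\times S^n)$ produces an $\R^{2n}$-bundle whose $L$-class is a signature. The problem is to realize a flat symplectic bundle by such a family without multiplying its signature by an uncontrolled integer. We show that, profinitely, all obstructions to doing so die on deep congruence subgroups of $\Sp_{2g}(\Z)$. We then show that the signature survives on these subgroups, at the cost of a factor eight.

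Both steps have precedents. Profinite completion was used in embedding calculus by Mezher \cite{Mezher}, to prove residual finiteness of mapping class groups. The survival of the signature in degree two is Deligne's theorem \cite{Deligne}, which Krannich and Randal-Williams \cite{KraRand} related to $bP$-spheres. Our treatment of congruence subgroups is a symplectic variant of the results of Calegari and Emerton \cite{Calegari,CE} on completed homology, and uses an argument with unipotent subgroups familiar from excision in $K$-theory, compare \cite{Charney}.

\subsection{Organization of the paper and other results}
Section~\ref{s:examples} gives examples, and Section~\ref{s:conv} collects known facts. Section~\ref{s:emb} constructs the Euclidean bundles. Sections~\ref{s:level} and~\ref{s:cong} carry out the two steps just described. In Section~\ref{s:main} they are combined into Theorem~\ref{th:main}, which maps the symplectic $K$-theory space $B\Sp_\infty(\Z)^+$ to the profinite completion of $\Omega^{2n}(\GG/\TOP_{2n})$. Theorems~\ref{th:b} and~\ref{th:c} are proved in Section~\ref{s:proof_bc}, and Theorem~\ref{th:a} in Section~\ref{s:proof_a}.

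\section{Examples and applications}\label{s:examples}

\subsection{The six-disc}
The proof of Theorem~\ref{th:a} gives $2^{2k-2}bP_{4k}\subset\Theta^{(6)}_{4k-1}$. For example, the subgroup $\Z/62$ of $\Theta_{11}=\Z/992$ comes from $\pi_4\Diff_\partial(D^6)$, the subgroup $\Z/127$ of $\Theta_{15}$ from $\pi_8\Diff_\partial(D^6)$, and the subgroup $\Z/(2047\cdot 691)$ of $\Theta_{23}$ from $\pi_{16}\Diff_\partial(D^6)$. The families come from $\pi_*\TOP_6$. They therefore lift to the group $\overline{\Diff}_\partial(D^6)\simeq\Omega^7\TOP_6$ of diffeomorphisms modulo immersions \cite{ST}.

\subsection{Other dimensions}
Since $i(d+1,k)$ divides $i(d,k)$, Theorem~\ref{th:b} implies
\[
\bigl|\log_2 i(d,k)-(2k-d/2)\bigr|\leq 7/2,\qquad 6\leq d\leq 4k-2.
\]

\subsection{Codimension at most two}
For $c=1,2$, the invertible elements of $\pi_0\Emb_\partial(D^{4k-2},D^{4k-2+c})$ are the reparameterizations of the trivial knot, and they form the group $\Theta_{4k-1}$, see \cite[Section~2]{ST}. Reparameterization commutes with graphing. Hence each such knot that has odd order and lies in $bP_{4k}$ is the graph of a $(4k-8)$-parameter family of knots $D^6\hookrightarrow D^{6+c}$.

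\subsection{What is left open}
We do not determine $\epsilon(n,k)$ or the best $e(d)$. The method does not apply to $D^4$ and $D^5$, to Kervaire spheres, or to spheres that do not bound parallelizable manifolds.

\section{Conventions and prerequisites}\label{s:conv}

From now on $n\geq3$ is odd and $d=2n$. The letter $m$ denotes a positive odd integer, related to $k$ by $m=2k-n$, so that $2m+d=4k$. We write $P_i$ for Postnikov truncation. A space is \emph{$\pi$-finite} if it has finitely many components, each with finitely many non-zero homotopy groups, all of them finite. The letter $A$ denotes a finite abelian group, used as trivial coefficients. The cohomology of a map $B'\to B$ is written $H^*(B,B')$.

\subsection{Profinite completion}
For a space $Y$, put $Y_s=P_s\prod_{p\leq s}(\F_p)_sY$, where $(\F_p)_s$ is the $s$-th stage of the Bousfield--Kan tower. This is a functorial tower under $Y$. Suppose $Y$ is simply connected with finitely generated homotopy groups. Then each $Y_s$ is simply connected and $\pi$-finite, and
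\begin{equation}\label{eq:completion}
\lim_s\pi_iY_s=\pi_iY\otimes\widehat\Z,\qquad \colim_s H^i(Y_s;A)=H^i(Y;A),
\end{equation}
see \cite[Chapters I, III, VI]{BK}. The space $\widehat Y=\holim_s Y_s$ is the product of the $p$-completions of $Y$.

Let $B$ be a finitely generated abelian group, and let $\{B_s\}$ be a tower of finite groups under $B$ such that $\widehat B\to\lim_sB_s$ is an isomorphism. By compactness:
\begin{enumerate}[(i)]
\item for each $s$ and all large $s'$, the maps $B_{s'}\to B_s$ and $B\to B_s$ have the same image;
\item the kernels of $B\to B_s$ are cofinal among the finite index subgroups of $B$.
\end{enumerate}

\subsection{Symplectic $K$-theory}
Put $\cK=B\Sp_\infty(\Z)^+$ and $\cK_N=B\Sp_\infty(\Z/N)^+$. These are simply connected infinite loop spaces, and $\KSp_i(\Z)=\pi_i\cK$ for $i>0$. The maps $B\Sp_{2g}(\Z)\to\cK$ and $B\Sp_{2g}(\Z/N)\to\cK_N$ are homology isomorphisms in a range that tends to infinity with $g$ and is independent of $N$ \cite{MvdK}. By \cite{BS}, it follows that $\cK$ has finitely generated homology and homotopy groups.

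The map $B\Sp_{2g}(\Z)\to B\Sp_{2g}(\R)\simeq BU(g)$ classifies the Hodge bundle $\cH$ and induces a map $\cK\to BU$. We write $\ch_m\in H^{2m}(\cK;\Q)$ for the component of the Chern character of $\cH$. Evaluation of $\ch_m$ is the homomorphism
\[
h\colon\KSp_{2m}(\Z)\longrightarrow\pi_{2m}BU=\Z .
\]

\begin{proposition}\label{p:hodge}
\begin{enumerate}[(a)]
\item There is a simply connected space $Y$ with a map $Y\to\cK[\frac12]$ such that $h\colon\pi_{2m}Y\to\Z[\frac12]$ is an isomorphism for all odd $m$, and all other homotopy groups of $Y$ vanish.
\item The homomorphism $h$ is surjective for all odd $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
After inverting $2$, the forgetful and Hodge maps identify $\KSp_i(\Z)$ with $K_i(\Z)^{(+)}\oplus(\pi_iBU)^{(-)}$, where the signs denote the eigenspaces of duality \cite[Section~3]{FGV}. For $Y$ take the fiber of the map from $\cK[\frac12]$ to the $(+)$-summand of $B\mathrm{GL}_\infty(\Z)^+[\frac12]$. This proves (a), and (b) away from $2$.

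The map $\KSp_i(\Z)\to\KSp_i(\Z[\frac12])$ is a $2$-local isomorphism for $i\geq1$ \cite{CDH}. By \cite{BerKar}, the space $B\Sp_\infty(\Z[\frac12])^+$ is $2$-adically the homotopy pullback of $BU\to BSp\leftarrow B\Sp_\infty(\F_3)^+$. The last space is the fiber of $\psi^3-1$ on $BSp$ \cite{Friedlander}. For odd $m$, the group $\pi_{2m}BSp$ is $0$ or $\Z/2$, and $\psi^3-1$ vanishes on it. So $\pi_{2m}B\Sp_\infty(\F_3)^+$ surjects onto it, and therefore $\pi_{2m}$ of the pullback surjects onto $\pi_{2m}BU$.
\end{proof}

The second paragraph of this proof is not needed for the odd-primary results.

\subsection{The signature formula}
Let $W_g=\#^g(S^n\times S^n)$. Let $\pi\colon\cW\to B$ be an oriented topological $W_g$-bundle, with vertical tangent microbundle $T_\pi$. The monodromy on $H_n(W_g)$ gives a map $\rho\colon B\to\cK$. The family signature theorem \cite{Meyer,RW} states that
\begin{equation}\label{eq:sign}
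\pi_!L_k(T_\pi)=\pm\,2^{m+1}\rho^*\ch_m\in H^{2m}(B;\Q).
\end{equation}
The sign depends only on $n$ and $k$. We absorb it into $L_k$.

\subsection{The spaces $Z$ and $Z'$}
Let $Z'=\Omega_0^d(\GG/\TOP)$, which is simply connected, and let $Z$ be the universal cover of $\Omega^d_0(\GG/\TOP_d)$. Kupers \cite{Kupers} proved that $\TOP_d$ has finitely generated homotopy groups for $d\neq4,5,7$. Hence so does $Z$.

Looping $L_k$ a total of $d$ times gives a class $\ell_m\in H^{2m}(Z';\Q)$. We use the same symbol for its pullback to $Z$. By the surgery description of $\pi_*(\GG/\TOP)$ \cite{KS}, the group $\pi_{2m}Z'=\pi_{4k}(\GG/\TOP)$ is infinite cyclic on a generator $\mu_m$ with
\[
\langle\ell_m,\mu_m\rangle=8 .
\]

\section{Self-embeddings and Euclidean bundles}\label{s:emb}

Fix $g\geq3$. Let $W_{g,1}$ be the complement of an open disc in $W_g$, and let $W$ be obtained from $W_{g,1}$ by deleting a closed $(d-1)$-disc from its boundary. Thus $\partial W\cong\R^{d-1}$, and $W$ is an open handlebody built from the half-space $\R^d_+$ with $2g$ handles of index $n$. Choose a framing of $W$ that is standard near $\partial W$.

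Consider framed $d$-manifolds $U$, $U'$ with boundary $\R^{d-1}$ and standard framing near it. As in \cite{ST}, put
\[
\Ebar_\partial(U,U')=\hofiber\bigl(\Emb_\partial(U,U')\to\Map_\partial(U,\mathrm{GL}_d(\R))\bigr),
\]
where the map is the derivative. A point of this space is an embedding together with a homotopy of framings. These are the mapping spaces of an $\infty$-category.

Let $\cE\subset\Ebar_\partial(W,W)$ consist of the components whose underlying embeddings are isotopic to restrictions of elements of $\Diff_\partial(W_{g,1})$. This is a grouplike monoid. Its action on $H=H_n(W)$ gives a homomorphism $\rho\colon\pi_0\cE\to\Sp_{2g}(\Z)$. The next two statements are variants of results in \cite{KupRand,Weiss21}.

\begin{lemma}\label{l:kreck}
The homomorphism $\rho$ has finite kernel, and its image has finite index.
\end{lemma}

\begin{proof}
By Kreck \cite{Kreck}, the image of $\pi_0\Diff_\partial(W_{g,1})\to\Sp_{2g}(\Z)$ has finite index. Its kernel $I$ surjects, with finite kernel, onto $\mathrm{Hom}(H,S\pi_nSO(n))$, where $S\pi_nSO(n)$ is the image of $\pi_nSO(n)$ in $\pi_nSO(n+1)$.

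The homotopy classes of framings of $W$ relative to $\partial W$ form a torsor over $\mathrm{Hom}(H,\pi_nSO(2n))$. The group $I$ acts on it by translations, through the stabilization $S\pi_nSO(n)\to\pi_nSO(2n)$. For odd $n$ this map has finite kernel and cokernel. So $I$ acts with finite stabilizers and finitely many orbits. It follows that the stabilizer of our framing in $\pi_0\Diff_\partial(W_{g,1})$ maps to $\Sp_{2g}(\Z)$ with finite kernel and image of finite index.

Finally, $\pi_0\cE$ surjects onto the image of this stabilizer in $\pi_0\Emb_\partial(W,W)$. The kernel is a quotient of $\mathrm{Hom}(H,\pi_{n+1}SO(2n))$, which is finite because $n+1$ is even.
\end{proof}

\begin{proposition}\label{p:bundle}
There are a finite connected cover $X$ of $B\cE$ and a map $\phi\colon X\to Z$ such that $\phi^*\ell_m=2^{m+1}\rho^*\ch_m$ in $H^{2m}(X;\Q)$ for all odd $m$.
\end{proposition}

\begin{proof}
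Let $\tEmb^{\cong}$ be the monoid of topological self-embeddings of $W$, relative to $\partial W$, that are isotopic to elements of $\Homeo_\partial(W_{g,1})$. By isotopy extension, the homotopy fiber of $\Homeo_\partial(W_{g,1})\to\tEmb^{\cong}$ is $\Homeo_\partial(D^d)$, see \cite[Section~4]{Kupers}. This map is therefore an equivalence by the Alexander trick. Both monoids act by pullback on the space $\mathrm{Fr}$ of trivializations of the tangent microbundle of $W$. The homotopies of framings that are part of the elements of $\cE$ define the first map in
\[
B\cE\longrightarrow \mathrm{Fr}\hq\tEmb^{\cong}\xleftarrow{\ \simeq\ }\mathrm{Fr}\hq\Homeo_\partial(W_{g,1}).
\]
Thus $B\cE$ carries a topological $W_{g,1}$-bundle with trivialized boundary and with a framing of its vertical tangent microbundle.

Cap off the boundary with $B\cE\times D^d$ to obtain a $W_g$-bundle $\pi\colon\cW\to B\cE$ with monodromy $\rho$. Collapsing $W_{g,1}$ in each fiber gives a map $c\colon\cW\to B\cE\times S^d$ of fiberwise degree one. Because of the framing, $T_\pi\cong c^*\xi$ for an $\R^d$-bundle $\xi$ over $B\cE\times S^d$ that is trivialized along $B\cE\times\{\infty\}$. It is classified by a map $B\cE\to\Omega^dB\TOP_d$.

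We claim that the stable spherical fibration of $\xi$ is trivial. Let $\mathrm{pr}\colon B\cE\times S^d\to B\cE$ be the projection. Atiyah duality for the fibers of $\pi$ and of $\mathrm{pr}$ gives maps of spectra parametrized over $B\cE$,
\[
S^0\longrightarrow\pi_*S^0\simeq\pi_!S^{-T_\pi}\xrightarrow{\ c\ }\mathrm{pr}_!S^{-\xi}\simeq\mathrm{pr}_*S^{TS^d-\xi}.
\]
The composite is a section of $S^{TS^d-\xi}$ over $B\cE\times S^d$. It has degree one at each point, since $c$ has degree one. It is therefore a trivialization, and the claim follows because $TS^d$ is stably trivial.

As $B\GG$ is a loop space, $\Omega^dB\GG$ is a retract of $\Map(S^d,B\GG)$. So $B\cE\to\Omega^dB\GG$ is null-homotopic, and we obtain a lift $B\cE\to\Omega^d(\GG/\TOP_d)$. Translate it to the base component. This does not change the pullback of $\ell_m$, which is a primitive class of positive degree. That pullback is $\mathrm{pr}_!L_k(\xi)=\pi_!L_k(T_\pi)$, and it is computed by \eqref{eq:sign}.

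By Lemma~\ref{l:kreck} and \cite{BMS}, the abelianization of $\pi_0\cE$ is finite. Hence our map lifts to $Z$ over a finite cover $X$.
\end{proof}

We now shrink $\cE$ to the union of components for which $X=B\cE$, and put $\Lambda=\pi_0\cE$. Lemma~\ref{l:kreck} continues to hold.

\section{Level structures on configuration spaces}\label{s:level}

Let $\Gamma_g(N)$ be the kernel of the surjection $\Sp_{2g}(\Z)\to\Sp_{2g}(\Z/N)$. In this section we show that, as far as maps to $\pi$-finite spaces are concerned, $X\to B\Sp_{2g}(\Z)$ has a section over $B\Gamma_g(N)$ once $N$ is sufficiently divisible.

\subsection{Embedding calculus}
Let $\cD_r$ be the $\infty$-category whose objects are the disjoint unions of $\R^d_+$ with at most $r$ copies of $\R^d$, and whose mapping spaces are $\Ebar_\partial(-,-)$. Write $\Map_r$ for the mapping spaces of presheaves of spaces on $\cD_r$. A framed manifold $U$ as in Section~\ref{s:emb} defines a presheaf $\cM^U=\Ebar_\partial(-,U)$. Its values are equivalent to the ordered configuration spaces of $U$. Put $\cM=\cM^W$. The values of $\cM$ are simply connected and have finitely generated homotopy groups.

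\begin{lemma}\label{l:calculus}
\begin{enumerate}[(a)]
\item The connectivity of $\Ebar_\partial(W,W)\to\Map_r(\cM,\cM)$ tends to infinity with $r$.
\item On $\cD_r$, the presheaf $\cM$ is obtained from representable presheaves by finitely many homotopy pushouts.
\end{enumerate}
\end{lemma}

\begin{proof}
The target in (a) is the $r$-th Taylor approximation of the functor $\Ebar_\partial(-,W)$ on open subsets of $W$, see \cite{BW,Turchin}. This functor is the fiber of a map from $\Emb_\partial(-,W)$ to a linear functor. The handles of $W$ have index $n\leq d-3$, so (a) is the convergence theorem of Goodwillie, Klein and Weiss \cite{GK,GW}.

Part (b) is the usual handle induction. Let $C_0,\dots,C_r$ be disjoint closed subsets of $U$ that miss $\partial U$. A configuration of at most $r$ points misses one of them. So on $\cD_r$ the presheaf $\cM^U$ is the homotopy colimit of the presheaves $\cM^{U\setminus C_S}$, where $\emptyset\neq S\subset\{0,\dots,r\}$ and $C_S=\bigcup_{i\in S}C_i$. If $U$ has handles of positive index, take for the $C_i$ parallel cocores of a handle of top index. Each $U\setminus C_S$ then has one handle fewer of that index, and its new handles have lower index. If $U$ has only $0$-handles, and more than $r$ of them, take for the $C_i$ entire $0$-handles. The process ends with objects of $\cD_r$.
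\end{proof}

Let $\iota_s\colon\cM\to\cM_s$ be obtained by applying the functor $(-)_s$ objectwise, and put
\[
\cE_s=\Map_s(\cM,\cM_s),
\]
with base point $\iota_s$. These spaces form a tower, on which $\cE$ acts by precomposition. The orbit of the base point gives maps $\cE\to\cE_s$. The proof of the next lemma is Sullivan's argument for spaces \cite{Sullivan}; compare also \cite{Mezher}.

\begin{lemma}\label{l:complete}
The spaces $\cE_s$ are $\pi$-finite. The map $\Lambda\to\lim_s\pi_0\cE_s$ is injective. For $i\geq1$, the group $\pi_i\cE$ is finitely generated, and $\pi_i\cE\to\lim_s\pi_i\cE_s$ is its profinite completion.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:calculus}(a), it suffices to fix $r$ and prove the corresponding statements for the maps $\Map_r(\cM,\cM)\to\Map_r(\cM,\cM_s)$.

For a presheaf $B$ of abelian groups on $\cD_r$, put $H^i(\cM;B)=\pi_0\Map_r(\cM,K(B,i))$. By Lemma~\ref{l:calculus}(b), these groups are computed from the values of $B$ by finitely many Mayer--Vietoris sequences. They therefore vanish above a degree that does not depend on $B$, and they are finite, or finitely generated, if the values of $B$ are. The same sequences and \eqref{eq:completion} give
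\begin{equation}\label{eq:coh}
\lim_sH^i(\cM;\pi_a\cM_s)=H^i(\cM;\pi_a\cM)\otimes\widehat\Z .
\end{equation}

Let $\mathcal N$ be $\cM$ or one of the $\cM_s$. Its values are simply connected, so there are natural fiber sequences
\[
\Map_r(\cM,P_a\mathcal N)\to\Map_r(\cM,P_{a-1}\mathcal N)\to\Map_r(\cM,K(\pi_a\mathcal N,a+1)).
\]
This tower starts with a point. By the vanishing statement above, it computes each homotopy group of $\Map_r(\cM,\mathcal N)$ after finitely many steps. In particular, $\Map_r(\cM,\cM_s)$ is $\pi$-finite.

Fix any $f\colon\cM\to\cM$, and let $G^i_a$ be the $i$-th homotopy group of $\Map_r(\cM,P_a\mathcal N)$ at the image of $f$. For $i\geq1$ there are exact sequences
\[
G^{i+1}_{a-1}\to H^{a-i}(\cM;\pi_a\mathcal N)\to G^i_a\to G^i_{a-1}\to H^{a-i+1}(\cM;\pi_a\mathcal N),
\]
in which the second map has central image. So for $\mathcal N=\cM$ all the groups $G_a^i$ are finitely generated and nilpotent. Profinite completion is exact on such groups, and $\lim_s$ is exact on towers of finite groups. By \eqref{eq:coh}, the five lemma and induction on $a$, the limit of the groups $G^i_a$ for $\cM_s$ is the profinite completion of the group $G^i_a$ for $\cM$.

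The components of $\Map_r(\cM,P_a\mathcal N)$ that lie over the component of $f$ in the previous stage correspond bijectively to the cokernel of $G^1_{a-1}\to H^a(\cM;\pi_a\mathcal N)$. For $\mathcal N=\cM$ this is a finitely generated abelian group. It injects into its profinite completion, which is the limit of the cokernels for the $\cM_s$. Injectivity on components follows by induction on $a$.
\end{proof}

\subsection{Level structures}
Let $X^s$ be the component of $\iota_s$ in the homotopy orbit space $\cE_s\hq\cE$. These spaces form a tower over $X$. One may think of a map to $\cM_s$ as a level structure on $W$. Let $\Lambda_s\subset\Lambda$ be the stabilizer of the component of $\iota_s$ in $\cE_s$. There is an exact sequence
\begin{equation}\label{eq:les}
\cdots\to\pi_2\cE\to\pi_2\cE_s\to\pi_2X^s\to\pi_1\cE\to\pi_1\cE_s\to\pi_1X^s\to\Lambda_s\to1 .
\end{equation}

By Lemma~\ref{l:complete}, the subgroups $\Lambda_s$ have finite index and trivial intersection. By Lemma~\ref{l:kreck}, for large $s$ the homomorphism $\rho$ identifies $\Lambda_s$ with a finite index subgroup of $\Sp_{2g}(\Z)$. In particular, $\Lambda$ is of type $FP_\infty$ \cite{BS}. Since the higher homotopy groups of $X$ are finitely generated, so are its homology groups.

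\begin{lemma}\label{l:acyclic}
One has $\colim_sH^*(B\Lambda_s,X^s;A)=0$.
\end{lemma}

\begin{proof}
We may assume $A=\F_p$. Let $T^s$ be the homotopy fiber of $X^s\to B\Lambda_s$. By \eqref{eq:les}, it is connected, has finite fundamental group, and has finitely generated homotopy groups. So each $H^b(T^s;\F_p)$ is finite. By the Serre spectral sequence, it suffices to show that $\colim_sH^b(T^s;\F_p)=0$ for $b>0$.

We apply Lemma~\ref{l:complete} and properties (i) and (ii) of Section~\ref{s:conv}. The towers $\{\mathrm{coker}(\pi_i\cE\to\pi_i\cE_s)\}_s$ are pro-trivial. So $\{\pi_1T^s\}$ is pro-trivial, and we may replace each $T^s$ by its universal cover. For $i\geq2$, the tower $\{\pi_iT^s\}$ is pro-isomorphic to $\{\ker(\pi_{i-1}\cE\to\pi_{i-1}\cE_s)\}$, and hence to $\{s!\,\Z^w\}$, where $w$ is the rank of $\pi_{i-1}\cE$.

The mod $p$ cohomology of $K(\Z^w,i)$ is generated by the fundamental classes under products and Steenrod operations. Multiplication by $p$ on $\Z^w$ therefore induces zero on it in positive degrees. Thus $\colim_sH^b(K(\pi_iT^s,i);\F_p)=0$ for $b>0$. The claim follows by induction over the Postnikov towers of the spaces $T^s$.
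\end{proof}

We will use Lemma~\ref{l:acyclic} in the following form. A \emph{test space of height $J$} is a simply connected $\pi$-finite space $Q$ with $\pi_iQ=0$ for $i>J$, together with finitely many pairs of classes
\[
(\lambda,\beta)\in H^i(Q;A)\times H^i(\cK;A),\qquad i\leq J .
\]
If $B$ is a space over $\cK$, a map $f\colon B\to Q$ is \emph{compatible} if $f^*\lambda=\beta|_B$ for each pair.

\begin{proposition}\label{p:level}
If a test space $Q$ admits a compatible map from $X$, then it admits one from $B\Gamma_g(N)$ for some $N$.
\end{proposition}

\begin{proof}
Restrict the given map to $X^s$, and extend it over $B\Lambda_s$ one Postnikov stage of $Q$ at a time. The successive obstructions lie in the groups $H^{i+1}(B\Lambda_s,X^s;\pi_iQ)$. By Lemma~\ref{l:acyclic}, each vanishes after $s$ is increased. We obtain an extension $f\colon B\Lambda_s\to Q$. The classes $f^*\lambda-\beta$ vanish on $X^s$, so they also vanish on $B\Lambda_s$ after a further increase of $s$. By the congruence subgroup property \cite{BMS}, the finite index subgroup $\Lambda_s\subset\Sp_{2g}(\Z)$ contains some $\Gamma_g(N)$.
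\end{proof}

\section{Congruence subgroups and relative $K$-theory}\label{s:cong}

Put $\Phi_N=\hofiber(\cK\to\cK_N)$. Using a functorial plus construction, we get maps $B\Gamma_g(N)\to\Phi_N$ over $\cK$ that are natural in $g$ and $N$. Order the levels $N$ by divisibility, and define
\[
\widetilde H^b_g=\bigoplus_{M\geq1}\colim_NH^b(\Gamma_g(N);\Z/M),\qquad
C^b_g=\bigoplus_{M\geq1}\colim_NH^b(\Phi_N,B\Gamma_g(N);\Z/M).
\]
These are discrete modules over the profinite group $\Sp_{2g}(\widehat\Z)$, and they form towers under restriction from $g+1$ to $g$. We sum over $M$ in order to obtain bounds on the genus that do not depend on the coefficients.

\begin{lemma}\label{l:unipotent}
The image of $\widetilde H^b_{g+1}\to\widetilde H^b_g$ is fixed by $\Sp_{2g}(\widehat\Z)$.
\end{lemma}

\begin{proof}
Let $e,f$ be the last hyperbolic pair of $\Z^{2g+2}$. The stabilizer of $e$ in $\Sp_{2g+2}(\Z)$ is $\Sp_{2g}(\Z)\ltimes R$, where $R$ is a Heisenberg group. It meets $\Gamma_{g+1}(N)$ in the group $\Gamma_g(N)\ltimes R(N)$, where $R(N)=R\cap\Gamma_{g+1}(N)$.

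The subgroups $R(N)$ are cofinal among the finite index subgroups of the finitely generated nilpotent group $R$. Hence $\colim_NH^b(R(N);A)=0$ for $b>0$. By the Hochschild--Serre spectral sequence, the projection induces an isomorphism
\[
\colim_NH^*(\Gamma_g(N);A)\xrightarrow{\ \cong\ }\colim_NH^*(\Gamma_g(N)\ltimes R(N);A).
\]
Conjugation by an element of $R$ does not change the projection, so $R$ acts trivially on the right-hand side. The restriction map $\mathrm{res}$ in the statement factors through that side. Thus $\mathrm{res}\circ\gamma=\mathrm{res}$ for all $\gamma\in R$.

The same holds for the opposite Heisenberg group, which is defined using $f$. The two groups contain all root elements that involve the last hyperbolic plane. By the commutator relations they generate $\Sp_{2g+2}(\Z)$. In particular, for $\gamma\in\Sp_{2g}(\Z)$ we have $\gamma\circ\mathrm{res}=\mathrm{res}\circ\gamma=\mathrm{res}$. This suffices, since $\Sp_{2g}(\Z)$ is dense in $\Sp_{2g}(\widehat\Z)$.
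\end{proof}

\begin{lemma}\label{l:prozero}
For each $b$, the tower $\{C^b_g\}_g$ is pro-zero: for every $g$ there is $g'\geq g$ such that $C^b_{g'}\to C^b_g$ vanishes.
\end{lemma}

\begin{proof}
Let $V_{g,N}$ be the homotopy pullback of $B\Sp_{2g}(\Z/N)\to\cK_N\leftarrow\cK$. There is a map $B\Sp_{2g}(\Z)\to V_{g,N}$ over $B\Sp_{2g}(\Z/N)$, which on fibers is $B\Gamma_g(N)\to\Phi_N$. By homological stability and the simple connectivity of $\cK_N$, both $B\Sp_{2g}(\Z)$ and $V_{g,N}$ map to $\cK$ by homology isomorphisms in a range that grows with $g$, independently of $N$. Take the relative Serre spectral sequences, pass to the colimit over $N$, and sum over $M$. The result is a spectral sequence, natural in $g$, with
\[
E_2^{a,b}=H^a_{\mathrm{cont}}(\Sp_{2g}(\widehat\Z);C^b_g).
\]
Its abutment vanishes in any given degree when $g$ is large.

Suppose inductively that the towers $\{C^{b'}_g\}$ are pro-zero for $b'<b$. Then so are all the terms $E_2^{a,b'}$ with $b'<b$. Since $E_\infty^{0,b}=0$ for large $g$, the tower of invariants $E_2^{0,b}$ is pro-zero as well.

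It remains to show that for every $g$, the image of $C^b_{g'}\to C^b_g$ consists of invariants when $g'$ is large. Choose $g'$ so that the invariants of $C^b_{g'-1}$ map to zero in $C^b_g$. Let $x\in C^b_{g'}$ and $\gamma\in\Sp_{2g}(\widehat\Z)$. The action on the cohomology of $\Phi_N$ is trivial, so $\gamma x-x$ comes from $\widetilde H^{b-1}_{g'}$. By Lemma~\ref{l:unipotent}, its image in $C^b_{g'-1}$ is invariant. Hence its image in $C^b_g$ is zero.
\end{proof}

\begin{proposition}\label{p:cong}
For every $J$ there is $g\geq3$ with the following property. If a test space $Q$ of height $J$ admits a compatible map from $B\Gamma_g(N)$ for some $N$, then it admits one from $\Phi_{N'}$ for some $N'$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:prozero}, we can choose $3\leq g_0\leq g_1\leq\dots\leq g_J=g$ such that all the maps $C^b_{g_{i+1}}\to C^b_{g_i}$ with $b\leq J+1$ vanish.

Extend the given map over $\Phi_N$ one Postnikov stage of $Q$ at a time. Each obstruction is a class of degree at most $J+1$ in the relative cohomology, with finite coefficients. It vanishes once we lower the genus from some $g_{i+1}$ to $g_i$ and replace $N$ by a multiple. After $J-1$ steps we obtain $f\colon\Phi_N\to Q$ whose restriction to $B\Gamma_{g_1}(N)$ is compatible.

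The classes $f^*\lambda-\beta$ therefore come from $H^*(\Phi_N,B\Gamma_{g_1}(N);A)$. The map from this group to $H^*(\Phi_N;A)$ factors through $H^*(\Phi_N,B\Gamma_{g_0}(N);A)$. So these classes vanish after $N$ is replaced by a multiple once more.
\end{proof}

The last lemma of this section shows that the spaces $\Phi_N$ retain the signature.

\begin{lemma}\label{l:e8}
There is a map $\delta\colon\cK\to\cK$ that lifts to $\Phi_N$ for every $N$ and satisfies $h(\delta_*y)=8h(y)$ for all odd $m$ and all $y\in\KSp_{2m}(\Z)$.
\end{lemma}

\begin{proof}
Let $L$ be a unimodular symmetric lattice. Tensoring symplectic modules with $L$ is a symmetric monoidal functor. It induces compatible self-maps $\tau_L$ of $\cK$ and $\cK_N$. Up to homotopy, the latter depends only on the isometry class of $L/NL$.

Let $L_1=E_8$, and let $L_2$ be the sum of four hyperbolic planes. Both are even unimodular lattices of rank eight and determinant one. They are therefore isometric over $\Z_p$ for every prime $p$ \cite[\S\S92--93]{OMeara}, and hence modulo every $N$. So $\delta=\tau_{L_1}-\tau_{L_2}$ becomes null-homotopic in $\cK_N$.

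If $L$ has signature $(u,v)$, tensoring with $L$ replaces $\cH$ by $\cH^{\oplus u}\oplus\overline{\cH}{}^{\oplus v}$. For odd $m$ this multiplies $\ch_m$ by $u-v$, which is $8$ for $L_1$ and $0$ for $L_2$.
\end{proof}

\section{The map from symplectic $K$-theory}\label{s:main}

\begin{theorem}\label{th:main}
There is a map $\Psi\colon\cK\to\widehat Z$ such that, for all odd $m$ and all $y\in\KSp_{2m}(\Z)$, the image of $\Psi_*y$ in $\pi_{2m}Z'\otimes\widehat\Z$ is $2^{m+1}h(y)\,\mu_m$.
\end{theorem}

\begin{proof}
For $t\geq2$, let $\mathcal S_t\subset[\cK,Z_t]$ be the set of classes $\psi$ such that $\psi_*y$ and $2^{m+1}h(y)\mu_m$ have the same image in $\pi_{2m}Z'_t$, for all odd $m$ and all $y$. The condition is empty for $2m>t$. The sets $\mathcal S_t$ form a tower. They are finite, because $\cK$ has finitely generated homology groups. If they are all non-empty, then so is their limit, and any element of the limit is represented by a map $\Psi$ as required.

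Fix $t$, and consider only those $m$ with $2m\leq t$. We make the following choices, in this order.
\begin{enumerate}[(1)]
\item Choose $g$ as in Proposition~\ref{p:cong} for $J=t$, and let $\phi\colon X\to Z$ be the map of Proposition~\ref{p:bundle} for this genus.
\item Choose an integer $D\geq1$ and integral lifts $\lambda_m\in H^{2m}(Z';\Z)$ of $D\ell_m$ and $\beta_m\in H^{2m}(\cK;\Z)$ of $2^{m+1}D\,\ch_m$ whose pullbacks to $X$ agree. This is possible by Proposition~\ref{p:bundle}, since $Z'$, $\cK$ and $X$ have finitely generated homology groups.
\item Choose $M\geq1$ that annihilates $\pi_*Z'_t$, and put $A=\Z/8DM$.
\item Using \eqref{eq:completion}, choose $u\geq t$ such that the reductions of the $\lambda_m$ come from classes $\lambda'_m\in H^{2m}(Z'_u;A)$. Then choose $v\geq u$ such that $\pi_{2m}Z'_v$ and $\pi_{2m}Z'$ have the same image in $\pi_{2m}Z'_u$.
\end{enumerate}

Put $Q=P_tZ_v$. In degrees at most $t$ it has the same cohomology as $Z_v$. So the pullbacks of the $\lambda'_m$, paired with the reductions of the $\beta_m$, make $Q$ a test space of height $t$. The composite $X\to Z\to Q$ is compatible. By Propositions~\ref{p:level} and~\ref{p:cong}, there is a compatible map $\Phi_N\to Q$ for some $N$. Precompose it with a lift of the map $\delta$ of Lemma~\ref{l:e8} to obtain $\psi\colon\cK\to Q$.

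Let $y\in\KSp_{2m}(\Z)$. By the choice of $v$, the image of $\psi_*y$ in $\pi_{2m}Z'_u$ is that of $z\mu_m$ for some integer $z$. Evaluating $\lambda'_m$ on it in two ways gives
\[
8Dz\equiv\langle\beta_m,\delta_*y\rangle=8D\cdot2^{m+1}h(y)\pmod{8DM}.
\]
Hence $z\equiv2^{m+1}h(y)\bmod M$, and the composite $\cK\to Q\to Z_t$ belongs to $\mathcal S_t$.
\end{proof}

\section{Proof of Theorems~\ref{th:b} and~\ref{th:c}}\label{s:proof_bc}

\begin{proof}[Proof of Theorem~\ref{th:b}]
Put $m=2k-n$. We first show that $i(2n,k)$ divides $2^{m+1}$. Let $I$ be the image of $\pi_{2m}Z\to\pi_{2m}Z'=\Z$. By Proposition~\ref{p:hodge}(b) there is $y$ with $h(y)=1$. Since $\pi_{2m}\widehat Z=\pi_{2m}Z\otimes\widehat\Z$, Theorem~\ref{th:main} shows that $2^{m+1}\in I\otimes\widehat\Z$. Hence $2^{m+1}\in I$.

We next show that $2^{m+1}$ divides $8\,i(2n,k)$. Let $\xi$ be an $\R^d$-bundle over $S^{4k}$ whose spherical fibration is stably trivial. We must prove that $2^{m+1}$ divides $\langle L_k(\xi),[S^{4k}]\rangle$.

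Let $\mathrm{MT}$ be the Thom spectrum of the inverse of the universal bundle over the $n$-connected cover of $B\TOP_d$. Let $\kappa\in H^{2m}(\Omega_0^\infty\mathrm{MT};\Q)$ be the class that corresponds to $L_k$ under the Thom isomorphism. Gomez-Lopez and Kupers \cite{GLK} proved that the Pontryagin--Thom map
\[
\mathop{\mathrm{hocolim}}_gB\Homeo_\partial(W_{g,1})\longrightarrow\Omega_0^\infty\mathrm{MT}
\]
is an integral homology isomorphism. It pulls $\kappa$ back to the class $\pi_!L_k(T_\pi)$ of the capped-off universal bundle. Since $BU$ is simply connected, the classifying map of the Hodge bundle extends to a map $\Omega_0^\infty\mathrm{MT}\to BU$. By \eqref{eq:sign}, the class $\kappa$ is the pullback of $2^{m+1}\ch_m$ along this map. Since $\ch_m$ is integral on $\pi_{2m}BU$, the values of $\kappa$ on $\pi_{2m}\mathrm{MT}$ are divisible by $2^{m+1}$.

The classifying map of $\xi$ lifts to the $n$-connected cover, because $4k>n$. This gives a map of spectra
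\[
S^{-d}\vee S^{2m}\simeq(S^{4k})^{-\xi}\longrightarrow\mathrm{MT}.
\]
The value of $\kappa$ on the second summand is $\pm\langle L_k(\xi),[S^{4k}]\rangle$, which proves the divisibility.

For the last statement of the theorem, note that $i(d,k)$ divides $i(6,k)$ when $d\geq6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:c}]
It suffices to treat $d=6$. Take $Y$ as in Proposition~\ref{p:hodge}(a). Since $p$ is odd, $\cK$ and $\cK[\frac12]$ have the same $p$-completion. So $\Psi$ gives maps
\[
Y^\wedge_p\longrightarrow\cK^\wedge_p\longrightarrow Z^\wedge_p\longrightarrow\bigl(\Omega^6_0(\GG/\TOP_6)\bigr)^\wedge_p\longrightarrow(Z')^\wedge_p .
\]
The homotopy groups of both ends are $\Z_p$ in the degrees $2m$ with $m$ odd, and zero otherwise. By Theorem~\ref{th:main}, the composite induces multiplication by $2^{m+1}$ in degree $2m$. It is therefore an equivalence, and its inverse provides the section.
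\end{proof}

\section{Proof of Theorem~\ref{th:a}}\label{s:proof_a}

The fiber sequence $\TOP_d/\OO_d\to\GG/\OO_d\to\GG/\TOP_d$ maps to its stable version. The stable connecting homomorphism
\[
\pi_{4k}(\GG/\TOP)\longrightarrow\pi_{4k-1}(\TOP/\OO)=\Theta_{4k-1}
\]
has image $bP_{4k}$. The $2$-part of the order of this cyclic group is $2^{2k-2}$ for even $k$ and $2^{2k-1}$ for odd $k$, see \cite{KM,KS}. The unstable connecting homomorphism factors through $\pi_{4k-1}\TOP_d$. Thus the composite
\begin{equation}\label{eq:connecting}
\pi_{4k}(\GG/\TOP_d)\to\pi_{4k-1}\TOP_d\to\pi_{4k-1}(\TOP_d/\OO_d)\to\Theta_{4k-1}
\end{equation}
has image $i(d,k)\,bP_{4k}$. By Theorem~\ref{th:b},
\begin{equation}\label{eq:inclusion}
2^{2k-n+1}\,bP_{4k}\subset\Theta^{(2n)}_{4k-1}\qquad\text{for odd $n$ with }3\leq n<2k .
\end{equation}

\begin{proof}[Proof of (a) and (b)]
Part (a) follows from the case $n=3$ of \eqref{eq:inclusion}. For (b), let $n$ be the odd one of $a+3$ and $a+4$. If $n>2k$, there is nothing to prove. Otherwise
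\[
\Sigma\in2^{2k-2-a}\,bP_{4k}\subset2^{2k-n+1}\,bP_{4k}\subset\Theta^{(2n)}_{4k-1}\subset\Theta^{(2a+8)}_{4k-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (c)]
After increasing $d$, we may assume that $d=2n$ with $n\geq3$ odd. We may also ignore finitely many $k$, and assume $4k-2>2d$. Let $\GG_d$ be the monoid of self-equivalences of $S^{d-1}$. The groups $\pi_{4k-2}\OO_d$ and $\pi_{4k-1}\GG_d$ are then finite; let $N_1$ and $N_2$ be their exponents.

The spaces $\OO_d$ and $\GG_d$ are built by finitely many fibrations from spheres and iterated loop spaces of spheres. The $2$-primary torsion in the homotopy groups of a given sphere has finite exponent, by James's theorem \cite{James}. So the $2$-part of $N_1N_2$ is at most $2^{c(d)}$, where $c(d)$ does not depend on $k$.

Suppose $\Sigma$ lifts to $x\in\pi_{4k-1}(\TOP_d/\OO_d)$. Then $N_1x$ lifts to some $x'\in\pi_{4k-1}\TOP_d$. The element $N_2x'$ vanishes in $\pi_{4k-1}\GG_d$, hence in $\pi_{4k-1}\GG$, and so it comes from $\pi_{4k}(\GG/\TOP_d)$. By \eqref{eq:connecting} and Theorem~\ref{th:b},
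\[
N_1N_2\,\Sigma\in2^{2k-n-2}\,bP_{4k}.
\]
The $2$-part of the order of this subgroup is at most $2^{n+1}$. Therefore $a\leq n+1+c(d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} P. L. Antonelli, D. Burghelea, P. J. Kahn. The non-finite homotopy type of some diffeomorphism groups. \emph{Topology} 11 (1972), 1--49.

\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre. Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$. \emph{Publ. Math. IH\'ES} 33 (1967), 59--137.

\bibitem{BerKar} A. J. Berrick, M. Karoubi. Hermitian $K$-theory of the integers. \emph{Amer. J. Math.} 127 (2005), 785--823.

\bibitem{BW} P. Boavida de Brito, M. Weiss. Manifold calculus and homotopy sheaves. \emph{Homology Homotopy Appl.} 15 (2013), 361--383.

\bibitem{BS} A. Borel, J.-P. Serre. Corners and arithmetic groups. \emph{Comment. Math. Helv.} 48 (1973), 436--491.

\bibitem{BK} A. K. Bousfield, D. M. Kan. Homotopy limits, completions and localizations. \emph{Lecture Notes in Math.} 304, Springer, 1972.

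\bibitem{BL} D. Burghelea, R. Lashof. The homotopy type of the space of diffeomorphisms. I, II. \emph{Trans. Amer. Math. Soc.} 196 (1974), 1--50.

\bibitem{Calegari} F. Calegari. The stable homology of congruence subgroups. \emph{Geom. Topol.} 19 (2015), 3149--3191.

\bibitem{CE} F. Calegari, M. Emerton. Homological stability for completed homology. \emph{Math. Ann.} 364 (2016), 1025--1041.

\bibitem{CDH} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, W. Steimle. Hermitian $K$-theory for stable $\infty$-categories III: Grothendieck--Witt groups of rings. arXiv:2009.07225.

\bibitem{Cerf} J. Cerf. La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie. \emph{Publ. Math. IH\'ES} 39 (1970), 5--173.

\bibitem{Charney} R. Charney. On the problem of homology stability for congruence subgroups. \emph{Comm. Algebra} 12 (1984), 2081--2123.

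\bibitem{CS} D. Crowley, T. Schick. The Gromoll filtration, $KO$-characteristic classes and metrics of positive scalar curvature. \emph{Geom. Topol.} 17 (2013), 1773--1789.

\bibitem{CSS} D. Crowley, T. Schick, W. Steimle. The Gromoll filtration, Toda brackets and positive scalar curvature. \emph{J. Topol.} 11 (2018), 1077--1111.

\bibitem{Deligne} P. Deligne. Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. \emph{C. R. Acad. Sci. Paris} 287 (1978), A203--A208.

\bibitem{FGV} T. Feng, S. Galatius, A. Venkatesh. The Galois action on symplectic $K$-theory. \emph{Invent. Math.} 230 (2022), 225--319.

\bibitem{Friedlander} E. M. Friedlander. Computations of $K$-theories of finite fields. \emph{Topology} 15 (1976), 87--109.

\bibitem{GRW} S. Galatius, O. Randal-Williams. Algebraic independence of topological Pontryagin classes. \emph{J. Reine Angew. Math.} 802 (2023), 287--305.

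\bibitem{GLK} M. Gomez-Lopez, A. Kupers. The homotopy type of the topological cobordism category. \emph{Doc. Math.} 27 (2022), 2107--2182.

\bibitem{GK} T. G. Goodwillie, J. R. Klein. Multiple disjunction for spaces of smooth embeddings. \emph{J. Topol.} 8 (2015), 651--674.

\bibitem{GW} T. G. Goodwillie, M. Weiss. Embeddings from the point of view of immersion theory. II. \emph{Geom. Topol.} 3 (1999), 103--118.

\bibitem{Gromoll} D. Gromoll. Differenzierbare Strukturen und Metriken positiver Kr\"ummung auf Sph\"aren. \emph{Math. Ann.} 164 (1966), 353--371.

\bibitem{Hatcher} A. Hatcher. A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$. \emph{Ann. of Math.} 117 (1983), 553--607.

\bibitem{James} I. M. James. On the suspension sequence. \emph{Ann. of Math.} 65 (1957), 74--107.

\bibitem{KM} M. A. Kervaire, J. W. Milnor. Groups of homotopy spheres. I. \emph{Ann. of Math.} 77 (1963), 504--537.

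\bibitem{KS} R. C. Kirby, L. C. Siebenmann. Foundational essays on topological manifolds, smoothings, and triangulations. \emph{Ann. of Math. Studies} 88, Princeton University Press, 1977.

\bibitem{KK} M. Krannich, A. Kupers. Pontryagin--Weiss classes and a rational decomposition of spheres. Preprint, 2025.

\bibitem{KraRand} M. Krannich, O. Randal-Williams. Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic. \emph{C. R. Math. Acad. Sci. Paris} 358 (2020), 469--473.

\bibitem{Kreck} M. Kreck. Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds. \emph{Lecture Notes in Math.} 763, Springer, 1979, 643--663.

\bibitem{Kupers} A. Kupers. Some finiteness results for groups of automorphisms of manifolds. \emph{Geom. Topol.} 23 (2019), 2277--2333.

\bibitem{KupRand} A. Kupers, O. Randal-Williams. On diffeomorphisms of even-dimensional discs. \emph{J. Amer. Math. Soc.} 38 (2025), 63--178.

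\bibitem{Meyer} W. Meyer. Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln. \emph{Bonner Math. Schriften} 53, 1972.

\bibitem{Mezher} F. Mezher. Residual finiteness of some automorphism groups of high dimensional manifolds. Preprint, 2024.

\bibitem{MvdK} B. Mirzaii, W. van der Kallen. Homology stability for unitary groups. \emph{Doc. Math.} 7 (2002), 143--166.

\bibitem{OMeara} O. T. O'Meara. Introduction to quadratic forms. Springer, 1963.

\bibitem{RW} O. Randal-Williams. The family signature theorem. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 154 (2024).

\bibitem{ST} P. Salvatore, V. Turchin. On the smoothing theory delooping of disc diffeomorphism and embedding spaces. arXiv preprint, 2024.

\bibitem{Sullivan} D. Sullivan. Genetics of homotopy theory and the Adams conjecture. \emph{Ann. of Math.} 100 (1974), 1--79.

\bibitem{Turchin} V. Turchin. Context-free manifold calculus and the Fulton--MacPherson operad. \emph{Algebr. Geom. Topol.} 13 (2013), 1243--1271.

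\bibitem{Weiss86} M. Weiss. Sph\`eres exotiques et l'espace de Whitehead. \emph{C. R. Acad. Sci. Paris} 303 (1986), 885--888.

\bibitem{Weiss21} M. Weiss. Rational Pontryagin classes of Euclidean fiber bundles. \emph{Geom. Topol.} 25 (2021), 3351--3424.

\end{thebibliography}
\end{document}
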